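\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ok}{\overline{k}}
\newcommand{\ma}{\mathcal{A}}
\newcommand{\mr}{\mathcal{R}}
\newcommand{\mpp}{\mathcal{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{\bf The Exact Exponent of Polynomial Equation Solving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polynomial equation system given by an arithmetic circuit with $L$
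nonscalar multiplications has at most $2^L$ isolated solutions. The time
bounds of the Kronecker solver and of symbolic homotopy methods are
quadratic in this number. The lower bounds of Castro, Giusti, Heintz,
Matera and Pardo show that exponential time is unavoidable for elimination
procedures of a restricted shape. We determine the exponent for algorithms
of arbitrary shape, assuming the Strong Exponential Time Hypothesis for the
lower bound only.

Our first main result is a probabilistic algorithm which decides whether
such a system with integer coefficients has a complex solution, and finds
the dimension of its solution set, in time $2^{L+O(\sqrt{L\log L})}$ times
a polynomial in the input size. Over a large prime field it computes within
the same bound a set of solutions containing all the isolated ones. Nothing
is assumed about the number of unknowns, multiplicities or the behaviour at
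infinity. Our second main result says that time $2^{(1-\varepsilon)L}$ for
the decision problem would refute the hypothesis. So would time
$d^{(1-\varepsilon)N}$ for $N+1$ equations of any fixed degree $d\ge2$ in
$N$ unknowns.
\end{abstract}

\tableofcontents

\section{Introduction. Basic notions.}

The cost of solving polynomial equations depends on the way the equations
are written down. The equation $X^{2^L}=1$ has a dense representation of
exponential length, although its left hand side can be evaluated by $L$
multiplications. The system
$$X_1^2=X_1,\ \ldots,\ X_L^2=X_L$$
has very small degrees and many unknowns, and it also requires $L$
multiplications. Both have $2^L$ solutions, and by the B\'ezout inequality
no system that can be evaluated with $L$ multiplications has more isolated
solutions. Thus $2^L$ is the natural yardstick for elimination when the
input is an arithmetic circuit.

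The algorithms designed for this data structure go back to \cite{GHMMP98}
and took their present form, the Kronecker solver, in \cite{GLS01}. For a
reduced regular sequence their running time is essentially quadratic in the
geometric degree of the system. This gives $4^L$ in the worst case.
Multiplicities and excess components are treated in \cite{Lec03} at a higher
cost. The bounds for symbolic homotopy methods (see e.g.\
\cite{HKPSW00}, \cite{SS18}) involve a product of two degrees and lead again
to $4^L$. Van der Hoeven and Lecerf \cite{HL21a} reached a nearly quadratic
bound in the number of solutions for generic dense systems over finite
fields. Almost linear bounds are known for two equations in two unknowns
(\cite{HL21b}, \cite{Vil23}). We are not aware of an earlier almost linear
bound in the situation considered here, where the input has polynomial size
and the exponential growth comes from the number of multiplications.

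In the opposite direction, Castro, Giusti, Heintz, Matera and Pardo
\cite{CGHMP03} asked whether exponential cost is a property of elimination
itself or of the data structures in use. They proved that robust elimination
procedures need exponentially large outputs, and that no universal procedure
which avoids branchings in certain subtasks runs in polynomial time. These
results are unconditional, but they say nothing about an algorithm which
branches freely or only decides solvability. For such algorithms one knows
NP--hardness, together with membership in the polynomial hierarchy under the
Generalized Riemann Hypothesis \cite{Koi96} and in the counting hierarchy
\cite{AGS26}. These statements do not determine the exponent.
\medskip

In this paper we show that the exponent is one. The cost of polynomial
equation solving is $2^{L+o(L)}$, and under a standard hypothesis no change
of algorithm or data structure can lower it.

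\subsection{The nonscalar length of an equation system.}

\begin{definition}\label{def:system}
A system of nonscalar length $L$ over a ring $R$ is a list of equations
\begin{equation}\label{eq:system}
a_j\,b_j=c_j\quad(1\le j\le L),\qquad \ell_1=0,\ \ell_2=0,\ \ldots
\end{equation}
where the $a_j,b_j,c_j,\ell_i$ are affine forms, i.e.\ polynomials of degree
at most one, in $R[X_1,\ldots,X_n]$. The number $n$ of unknowns and the number
of linear equations are arbitrary. The size $s$ of the system is the bit
length of the list of all coefficients.
\end{definition}

Let a division--free circuit with $L$ nonscalar multiplications be given.
Introducing one unknown for the result of each multiplication, and equating
the outputs to zero, we obtain a system (\ref{eq:system}) with an isomorphic
solution set. Conversely, (\ref{eq:system}) is evaluated with $L$ nonscalar
multiplications. Systems of this shape arise for instance in the algebraic
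analysis of ciphers and hash functions over large prime fields
\cite{BBL24}.

Our first main result (Theorems \ref{thm:fp} and \ref{thm:z} below) may be
stated as follows:
\smallskip

\noindent{\em there is a probabilistic algorithm with running time
$$2^{L+O(\sqrt{L\log L})}\,s^{O(1)}$$
which, for any system of nonscalar length $L$ over $\Z$, decides whether it
has a complex solution, computes the dimension of the solution set, and
counts the solutions if they are finite in number. Over a prime field $\F_p$
with $p$ larger than a constant times $4^L$, the same time suffices to compute
a geometric resolution of a set of solutions containing all isolated
solutions.}
\smallskip

The last statement is optimal up to the factor $2^{o(L)}s^{O(1)}$, because
the output may have $2^L$ coefficients. For the decision problem the output is
a single bit, and an unconditional superpolynomial lower bound would imply
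${\rm P}\ne{\rm NP}$. Our second main result (Theorem \ref{thm:lower}) is
therefore conditional:
\smallskip

\noindent{\em under the Strong Exponential Time Hypothesis, for no
$\varepsilon>0$ can solvability be decided in time
$2^{(1-\varepsilon)L}s^{O(1)}$. Moreover, for no fixed $d\ge2$ can the
solvability of $N+1$ equations of degree at most $d$ in $N$ unknowns be
decided in time $d^{(1-\varepsilon)N}s^{O(1)}$.}

\subsection{The r\^ole of the deformation curve.}

A symbolic homotopy places the given system on a curve with $2^L$ branches
and expands every branch up to an order of about $2^L$. This is the origin of
the quadratic cost. We also use such a curve, but we represent a function on
it by expansions of length only $2^{o(L)}$, taken at the poles. Three
observations make this possible.

First, at a pole exactly one factor of each product $a_jb_j$ is large. The
pattern of large factors is a vector of $L$ bits, and these bits are the
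values of explicit functions. They map the poles into a grid. Secondly,
interpolation on a grid is cheap, and it produces functions with prescribed
principal parts up to a small error. This gives a division with remainder on
the curve. Thirdly, by means of this division even exponentially high powers
of a function have representatives with small poles modulo another function.
The residue theorem then turns the power sums over the solutions into sums
over the poles, and all of these can be computed together.

For a degenerate system some branches escape to infinity. We do not follow
them. Instead we use the division with remainder a second time, in order to
construct a function which vanishes on them.

Several ingredients are known. Deformations starting from products of linear
forms come from numerical homotopy methods (see e.g.\ \cite{MS87}), and the
recovery of isolated solutions as limits is as in \cite{Can90}. The passage
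from traces to a parametrization of the solutions is that of \cite{Rou99} and
\cite{BSS03} (see also \cite{Sho94}). The splitting of an exponent into digits,
followed by fast multivariate evaluation, is due to Kedlaya and Umans
\cite{KU11}. Computing on a curve by values at points appears in
\cite{KM07}, and our division is in the spirit of Barrett's reduction
\cite{Bar86}. What we add is the division with remainder on the deformation
curve in almost linear time, and its use for degenerate systems. In the lower
bound, the packing of many Boolean tests into few integer products by Chinese
remaindering is an idea from the work of Chen \cite{Che20} on inner products.
\medskip

The paper is organized as follows. Section \ref{sec:notions} fixes the
language and collects the results that we quote. Section \ref{sec:curve}
describes the deformation and its poles, and Section \ref{sec:arith} develops
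the arithmetic on the curve. In Section \ref{sec:elim} we prove the upper
bounds and in Section \ref{sec:lower} the lower bounds. The Appendix contains
a proof of the variant of the Kedlaya--Umans algorithm which we need.

\section{Notions and notations.}\label{sec:notions}

\subsection{Language and tools from algebraic geometry.}

In Sections \ref{sec:notions}--\ref{sec:elim} we write $k:=\F_p$ for a prime
field and $\ok$ for its algebraic closure. Solutions are always taken in an
algebraically closed field. The degree of an affine variety is the sum of the
degrees of its irreducible components, and it satisfies the B\'ezout
inequality \cite{Hei83}. Hence the solution set $V$ of (\ref{eq:system})
has degree at most $2^L$. The empty set has dimension $-1$.

A {\em geometric resolution} of a finite set $Z\subset\A^n(\ok)$ consists of
an affine form $u$, a squarefree polynomial $Q\in k[T]$ and polynomials
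$v_1,\ldots,v_n\in k[T]$ of degree less than $\deg Q$, such that
$\theta\mapsto(v_1(\theta),\ldots,v_n(\theta))$ is a bijection from the roots
of $Q$ onto $Z$ with inverse $u$.

We use the theory of function fields of one variable over $k$ as in
\cite{Sti09}. A place of a finite product $\ma$ of such fields is a place of
one of its factors. For a place $P$ we write $k_P$ for the residue field,
$\ord_P$ for the normalized valuation and $\res_P$ for the residue of a
differential, including the trace from $k_P$ to $k$.

Let $\mpp$ be a finite set of places which meets every factor of $\ma$, and
let $\mr$ be the ring of elements which are regular outside $\mpp$. It is a
product of Dedekind domains. Let $g\in\mr$ be nonzero in every factor. Then
$\mr/g\mr$ has dimension $-\sum_{P\in\mpp}[k_P:k]\ord_Pg$ over $k$. For
$f\in\mr$ we denote by $\Tr_g(f)$ the trace of the multiplication by $f$ on
this space. By the residue theorem,
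\begin{equation}\label{eq:trace}
\Tr_g(f)=\sum_{P\notin\mpp}\ord_P(g)\,\Tr_{k_P/k}f(P)
=-\sum_{P\in\mpp}\res_P\Big(f\,\frac{dg}{g}\Big).
\end{equation}

In order to pass from $\C$ to finite fields we use the following case of a
theorem of D'Andrea, Ostafe, Shparlinski and Sombra
\cite[Theorem 2.1]{DOSS19}.

\begin{lemma}\label{lem:doss}
Let $\sigma$ polynomials of $\Z[X_1,\ldots,X_n]$ be given, of degree at most
two and with coefficients of absolute value at most $e^h$. Suppose that they
have a finite number of common complex zeros (possibly none). There is a
positive integer $\mathfrak A$ with
$$\log_e\mathfrak A\le(11n+4)2^{3n+1}h+(55n+99)2^{3n+2}\log_e((2n+5)\sigma)$$
such that for each prime $p\nmid\mathfrak A$ they have the same number of
common zeros over $\overline{\F}_p$.
\end{lemma}

\subsection{Algorithmic models and complexity measures.}

Time means bit operations on a random access machine with access to random
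bits. All algorithms are stopped when they exceed their stated time bound, and
this counts as an error. The symbol $\log$ denotes the logarithm to the base
two.

We use freely the following standard facts \cite{GG13}. Products, greatest
common divisors, modular inverses and Pad\'e approximants of univariate
polynomials cost an almost linear number of field operations. So does the
recovery of a polynomial of degree less than $p$ from the power sums of its
roots \cite{BFSS06}. Finite fields can be constructed, and polynomials over
them factored, in probabilistic polynomial time. By repetition we make the
total error probability of these last subroutines smaller than $1/p$.

Throughout we put
$$D:=2^L,\qquad r:=\Big\lceil\sqrt{L/\log L}\,\Big\rceil,\qquad
\beta:=\Big\lceil\frac{\log(4LD)}{r}\Big\rceil,\qquad m:=2^\beta .$$
Then $4LD\le m^r\le 2^r\cdot4LD$, and both $m$ and $r^r$ are
$2^{O(\sqrt{L\log L})}$. Adding equations $0\cdot0=0$ if necessary, we may
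assume that $L$ exceeds an absolute constant, so that $L\le m\le D$. We also
assume $p>4LD$. The letter $\sT$ stands for any quantity of the form
$$\sT=2^{L+O(\sqrt{L\log L})}(\log p)^{O(1)}.$$
Factors $m^{O(1)}$ are thus absorbed by $\sT$. We fix once a model of
$\F_{p^j}$ for each $j\le L$.

\begin{lemma}\label{lem:ku}
Let $R:=\F_{p^j}[\tau]/(\tau^\Pi)$ with $j\le L$, and let at most $m^r$ points
$x_i\in R^r$ be given. Each of the following tasks can be performed in time
$\sT\,\Pi^{O(1)}$.
\begin{itemize}
\item[(i)] Given $h\in R[Y_1,\ldots,Y_r]$ of degree less than $m$ in each
variable, compute all values $h(x_i)$.
\item[(ii)] Given weights $y_i\in R$, compute the sums $\sum_iy_i\,x_i^\nu$
for all multi--indices $\nu\in\{0,\ldots,m-1\}^r$.
\end{itemize}
\end{lemma}

This is a form of the main algorithm of \cite{KU11}. A proof with our
parameters is given in the Appendix.

The {\em Strong Exponential Time Hypothesis} \cite{IP01} is used in its
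version for probabilistic algorithms. It says that for every $\varepsilon>0$
there is a $\kappa$ such that no bounded--error algorithm decides the
satisfiability of $\kappa$--CNF formulas in $n$ variables in time
$O(2^{(1-\varepsilon)n})$. We also need the Sparsification Lemma
\cite{IPZ01}: for all $\kappa$ and $\eta>0$ there is a constant $C$ such that
a $\kappa$--CNF formula in $n$ variables can be rewritten, in time
$2^{\eta n}n^{O(1)}$, as a disjunction of at most $2^{\eta n}$
$\kappa$--CNF formulas in the same variables with at most $Cn$ clauses each.

\section{A deformation with explicit poles.}\label{sec:curve}

Until the end of Section \ref{sec:square} we consider a {\em square} system
\begin{equation}\label{eq:square}
a_jb_j=c_j\qquad(1\le j\le L)
\end{equation}
with arbitrary affine forms of $k[W_1,\ldots,W_L]$. We write
$W:=(W_1,\ldots,W_L)$, and a bar denotes the part of an affine form which is
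linear in $W$.

\subsection{The deformation.}

Choose affine forms $\alpha_j,\gamma_j\in k[W]$ independently and uniformly at
random, and put
$$A_j:=a_j+T\alpha_j,\qquad B_j:=b_j+T\gamma_j,\qquad H_j:=A_jB_j-c_j.$$
For $S\subset\{1,\ldots,L\}$ let $(A_j^S,B_j^S)$ be $(A_j,B_j)$ if $j\in S$, and
$(B_j,A_j)$ otherwise. Let $\alpha_j^S$ and $\gamma_j^S$ be the coefficients of
$T$ in $A_j^S$ and $B_j^S$. Denote by $M_S(T)$ the $L\times L$ matrix of the
linear forms $\overline A_1^S,\ldots,\overline A_L^S$ and by $\Delta_S(T)$ its
determinant. Our first requirement is:
\begin{itemize}
\item[(G1)] $\Delta_S$ has degree $L$, and its nonzero roots are simple.
\end{itemize}
Suppose that (G1) holds. Then $\alpha_1^S,\ldots,\alpha_L^S$ have a unique
common zero $\omega_S\in k^L$. At a nonzero root $\theta$ of $\Delta_S$ we have
$0\ne\Delta_S'(\theta)=\operatorname{tr}(\operatorname{adj}M_S(\theta)\cdot
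M_S')$. Hence $M_S(\theta)$ has corank one, and if $v$ and $v^*$ span its right
and left kernels, then
\begin{equation}\label{eq:simple}
v^*M_S'\,v\ne0 .
\end{equation}
We require furthermore, for all $j$ and all nonzero roots $\theta$:
\begin{itemize}
\item[(G2)] $\gamma_j^S(\omega_S)\ne0$;
\item[(G3)] $\overline B_j^S(\theta,v)\ne0$;
\item[(G4)] $v^*z\ne0$, where $z$ is the column vector with entries
$z_j:=A_j^S(\theta,0)-\overline c_j(v)/\overline B_j^S(\theta,v)$.
\end{itemize}

\begin{lemma}\label{lem:generic}
With probability at least $1-5L^2D/p$, conditions (G1)--(G4) hold for all $S$.
\end{lemma}

\begin{proof}
Fix $S$. The forms $\alpha_j^S,\gamma_j^S$ are again independent and uniform.
Let $\rho$ be the rank of $M_S(0)$. Then $\Delta_S=T^{L-\rho}\widetilde\Delta$,
where $\widetilde\Delta$ has formal degree $\rho$ and its coefficients are
polynomials of degree at most $L$ in the entries of $M_S'$. Condition (G1)
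holds if the leading coefficient and the discriminant of $\widetilde\Delta$ are
nonzero (the discriminant is taken to be $1$ for $\rho\le1$). Their product has
degree at most $2L^2$ in the entries of $M_S'$. It is not the zero polynomial:
in bases where $M_S(0)=\operatorname{diag}(1,\ldots,1,0,\ldots,0)$, the choice
$M_S'=\operatorname{diag}(1,2,\ldots,L)$ makes $\widetilde\Delta$ a nonzero
multiple of $\prod_{i\le\rho}(1+iT)$. Hence (G1) fails with probability at most
$2L^2/p$.

Now fix the $\alpha_j^S$ such that (G1) holds. Each expression in (G2) and (G3)
is a nonconstant affine function of the coefficients of $\gamma_j^S$, because
$\theta\ne0$ and $v\ne0$. It vanishes with probability at most $1/p$. Finally
fix all linear parts such that (G1) and (G3) hold. Then $v^*z$ is a nonconstant
affine function of the constant terms of the $\alpha_j^S$. Altogether the
failure probability for $S$ is at most $(2L^2+L+L^2+L)/p$.
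\end{proof}

From now on we assume that (G1)--(G4) hold for all $S$. We write $\delta_S$ for
the squarefree polynomial obtained from $\Delta_S$ by removing all factors $T$.

\subsection{The places of the curve.}

Let $t$ be transcendental over $k$ and put
$$\ma:=k(t)[W]/\big(H_1(t,W),\ldots,H_L(t,W)\big).$$
We denote the class of $W$ by $w=(w_1,\ldots,w_L)$, and we keep the letters
$A_j,B_j,c_j$ for the classes of these forms. Let $\mpp_\infty$ be the set of
poles of $t$. Let $\mpp_1$ be the set of places $P$ with $t(P)\ne0,\infty$ at
which some $w_i$ has a pole, and let $\mpp:=\mpp_1\cup\mpp_\infty$. The next
statement justifies this terminology and assigns a {\em label} $S$ to each place
of $\mpp$.

\begin{proposition}\label{prop:curve}
The algebra $\ma$ is a product of function fields and has dimension $D$ over
$k(t)$. Moreover:
\begin{itemize}
\item[(i)] $\mpp_\infty$ consists of one rational place for each label $S$. At
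these places $\tau:=1/t$ is a local parameter and all $w_i$ are regular.
\item[(ii)] $\mpp_1$ consists of one place $P$ for each label $S$ and each monic
irreducible factor $\pi$ of $\delta_S$. Here $\theta:=t(P)$ is a root of $\pi$
and $k_P=k(\theta)$. The completion is $k_P((\tau))$ with $\tau:=t-\theta$, and
the $w_i$ have at most simple poles.
\item[(iii)] At a place of $\mpp$ with label $S$, each $B_j^S$ has a simple pole
and each $A_j^S$ is regular.
\item[(iv)] The functions $t^{2L}w_i$ are regular outside $\mpp$.
\item[(v)] The expansions of $t,w_1,\ldots,w_L$ modulo $\tau^\Pi$ at all places
of $\mpp$ can be computed in time $\sT\,\Pi^{O(1)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Since no $\Delta_S$ is zero, the leading forms $\overline A_j\overline B_j$ have
no nontrivial common zero over $\overline{k(t)}$. Hence $\ma$ has dimension $D$
by B\'ezout's Theorem. Modulo $1/t$ the equations $t^{-2}H_j=0$ become
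$\alpha_j\gamma_j=0$. By (G1) and (G2), the $\omega_S$ are $D$ distinct
nonsingular solutions of this system. They lift to $D$ solutions in
$k[[1/t]]^L$, and therefore $\ma\otimes_{k(t)}k((1/t))\cong k((1/t))^D$. This
proves the first assertion and (i).

To prove (ii), homogenize the $H_j$ with respect to $W$, using a new variable
$W_0$. A solution of the form $(\theta,(0:v))$ with $\theta\ne0$ satisfies
$\overline A_j\overline B_j=0$ for all $j$. Thus $M_S(\theta)v=0$ for some $S$,
and $S$ is unique by (G3). Conversely, every nonzero root of $\Delta_S$ gives
exactly one such solution with label $S$. Near this point the equations are
equivalent to
$$\widetilde A_j^S-W_0\,\widetilde c_j/\widetilde B_j^S=0\qquad(1\le j\le L),$$
where the tilde denotes homogenization to degree one. Their Jacobian matrix with
respect to $(W_0,W)$ at the point is $(z\mid M_S(\theta))$, which has rank $L$
by (G4). By Hensel's Lemma there is a unique solution
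$(W_0(\tau):W(\tau))$ through the point for $T=\theta+\tau$, and it is defined
over $k(\theta)[[\tau]]$. Differentiating at $\tau=0$ and multiplying by $v^*$
we obtain
$$v^*M_S'\,v+(v^*z)\,W_0'(0)=0 .$$
By (\ref{eq:simple}), $W_0(\tau)$ has a simple zero. The solution
$w=W(\tau)/W_0(\tau)$ therefore defines a place with the properties stated in
(ii). Every place of $\mpp_1$ is centered at one of the points considered, and by
uniqueness it is the place just constructed.

The function $B_j^S$ has a simple pole by (G2) on $\mpp_\infty$ and by (G3) on
$\mpp_1$. Since $c_j$ has at most a simple pole, $A_j^S=c_j/B_j^S$ is regular.
This proves (iii).

For (iv) only the places $P$ with $t(P)=0$ need an argument. Let $|\cdot|$ be an
absolute value associated with $P$, and suppose that $\|w\|:=\max_i|w_i|>1$. From
$|A_j|\,|B_j|=|c_j|\le\|w\|$ we obtain a set $S$ with $|A_j^S|\le\|w\|^{1/2}$ for
all $j$. Hence $\|M_S(t)w\|\le\|w\|^{1/2}$. Multiplication by the adjugate matrix
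gives $|\Delta_S(t)|\,\|w\|\le\|w\|^{1/2}$. Since $\Delta_S$ is a nonzero
polynomial of degree $L$, we have $|\Delta_S(t)|\ge|t|^L$, and so
$\|w\|\le|t|^{-2L}$.

Finally, for each of the $D$ labels we compute and factor $\Delta_S$, choose a
root of each factor in the appropriate fixed field $\F_{p^j}$, and lift the
nonsingular solutions found above by Newton's iteration. This takes time
$(L\,\Pi\log p)^{O(1)}$ per label.
\end{proof}

Note that $\mpp$ has at most $(L+1)D\le m^r$ elements. We make no claim about the
places above $t=0$ beyond (iv), and we shall never compute expansions there.

\section{Computing with short expansions.}\label{sec:arith}

Let $\mr$ be the ring of elements of $\ma$ which are regular outside $\mpp$. It
contains $t$ and the functions $t^{2L}w_i$. A {\em local family} is a tuple
$y=(y_P)_{P\in\mpp}$ with $y_P\in k_P((\tau))$. We identify an element of $\ma$
with the family of its expansions, and we put
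$$\pol(y):=\max\big(0,\ \max_{P\in\mpp}(-\ord_Py_P)\big).$$
We say that $y$ is known to {\em precision} $\Pi$ if every $y_P$ is known modulo
$\tau^\Pi$. Precision $0$ means that the principal parts are known.

\subsection{Approximation of principal parts.}

For $1\le j\le L$ define
$$\zeta_j:=t^{2L}(A_j+B_j)\in\mr,\qquad \rho_j:=t^{2L}B_j/\zeta_j\in\ma .$$
By Proposition \ref{prop:curve}(iii), $\zeta_j$ has a pole of order exactly $1$ at
each place of $\mpp_1$ and of order exactly $2L+1$ at each place of
$\mpp_\infty$. The function $\rho_j$ is regular on $\mpp$. At a place with label
$S$ its value is $1$ if $j\in S$ and $0$ otherwise.

We group these bits into $r$ blocks of length $\beta$. With $\rho_j:=0$ for $j>L$,
put
$$\sigma_i:=\sum_{l=1}^{\beta}2^{l-1}\rho_{(i-1)\beta+l}\quad(1\le i\le r),\qquad
\sigma:=(\sigma_1,\ldots,\sigma_r).$$
The value of $\sigma$ at a place with label $S$ is a point $\sigma(S)$ of the grid
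$\{0,\ldots,m-1\}^r\subset k^r$. Distinct labels give distinct points. Finally put
$$G:=(\zeta_1\cdots\zeta_L)^m,\qquad K:=(2L+1)Lm .$$
The function $G$ has poles of order exactly $Lm$ on $\mpp_1$ and exactly $K$ on
$\mpp_\infty$. Multiplying $\sigma_i$ by the $\zeta_j$ of its block gives an
element of $\mr$. Consequently
\begin{equation}\label{eq:frame}
G\,h(t,\sigma)\in\mr
\end{equation}
for every $h\in k[T,Y_1,\ldots,Y_r]$ of degree less than $m$ in each $Y_i$.

\begin{lemma}\label{lem:approx}
Let $y$ be a local family with $\pol(y)\le E$, known to precision $0$. There is an
element $q\in\mr$, depending only on the principal parts of $y$, such that
$\pol(y-q)\le K$. It can be computed to any precision $\Pi\ge0$ in time
$\sT\,(E+\Pi+1)^{O(1)}$.
\end{lemma}

\begin{proof}
We subtract elements of $\mr$ from $y$ one after the other, and $q$ will be their
sum. We keep the letter $y$ for the current remainder.

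{\em First phase.} For $i=E,E-1,\ldots,1$ we proceed as follows. By induction $y$
has poles of order at most $Lm+i$ on $\mpp_1$. Hence $y/(G\zeta_1^i)$ has a value in
$k_P$ at each $P\in\mpp_1$. For a fixed label $S$, the residue fields of these
places are the factors of $k[T]/(\delta_S)$. By the Chinese Remainder Theorem there
is therefore a polynomial $h_S\in k[T]$ of degree less than $L$ such that
$h_S(t(P))$ is the given value for all $P\in\mpp_1$ with label $S$. By interpolation
on the grid we find $h\in k[T,Y]$, of degree less than $L$ in $T$ and less than $m$
in each $Y_l$, with
$$h(T,\sigma(S))=h_S(T)\qquad\text{for all }S.$$
At unused grid points we prescribe the value zero. We subtract
$G\,\zeta_1^i\,h(t,\sigma)$, which belongs to $\mr$ by (\ref{eq:frame}). This lowers
the bound on $\mpp_1$ to $Lm+i-1$.

At the end of this phase the poles of $y$ have order at most $Lm$ on $\mpp_1$, and
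at most $K+E_1$ on $\mpp_\infty$, where $E_1:=(2L+1)E+L$.

{\em Second phase.} For $i=E_1,E_1-1,\ldots,1$, by induction $y$ has poles of order
at most $K+i$ on $\mpp_\infty$. There is one place of $\mpp_\infty$ for each label,
and it is rational. We interpolate $h\in k[Y]$ such that $h(\sigma)$ and $y/(Gt^i)$
have the same values on $\mpp_\infty$, and we subtract $G\,t^i\,h(\sigma)$. This
lowers the bound on $\mpp_\infty$ by one. Since $t$ is regular on $\mpp_1$, the
bound $Lm$ is preserved there. At the end $\pol(y)\le K$.

Only principal parts of the given family were read. There are $E+E_1$ steps. In each
of them the interpolation is done one variable at a time and costs
$m^{r+O(1)}$ field operations. It remains to expand the function that is subtracted.
The coefficients of $h$ with respect to $T$ are at most $L$ polynomials in $Y$. They
have to be evaluated at the expansions of $\sigma$, which are power series, modulo
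$\tau^{\Pi+O(K+E_1)}$. This is Lemma \ref{lem:ku}(i), applied separately to the places
of each degree $j\le L$. The remaining operations are done place by place.
\end{proof}

\subsection{Arithmetic modulo a function.}

We call $g\in\mr$ a {\em modulus} if
$$-(2L+1)\le\ord_Pg\le0\qquad\text{for all }P\in\mpp,$$
and if $g$ can be computed to any precision $\Pi\ge1$ in time $\sT\,\Pi^{O(1)}$. For
example, $t$ is a modulus.

Let $g$ be a modulus and let $f\in\mr$ be known to a precision $\Pi\ge0$. Since $1/g$
is regular on $\mpp$, the principal parts of $f/g$ are known. Applying Lemma
\ref{lem:approx} to them we obtain $q\in\mr$, and we call $f-qg$ the {\em remainder}
of $f$. It is congruent to $f$ modulo $g\mr$, and
\begin{equation}\label{eq:rem}
\pol(f-qg)\le K+2L+1 .
\end{equation}
Both $q$ and $g$ are available to arbitrary precision. Hence the remainder is again
known to precision $\Pi$.

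\begin{proposition}\label{prop:arith}
Let $g$ be a modulus, $E\ge K+2L+1$ and $\Pi\ge0$. Let $f,h\in\mr$ satisfy
$\pol(f),\pol(h)\le E$, and suppose that they are known to precision $\Pi+2Erm$. In
time $\sT\,(E+\Pi)^{O(1)}$ one can compute
\begin{itemize}
\item[(i)] the traces $\Tr_g(hf^\nu)$ for all $0\le\nu<m^r$;
\item[(ii)] for any given $\Phi\in k[T]$ of degree less than $m^r$, an element
$\eta\in\mr$ to precision $\Pi$, with $\eta\equiv\Phi(f)\bmod g\mr$ and
$\pol(\eta)\le Erm$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $f_1:=f$. We obtain $f_{i+1}$ from $f_i$ by squaring $\beta$ times, taking the
remainder after each squaring. By (\ref{eq:rem}) this gives $f_1,\ldots,f_r\in\mr$ with
$$f_i\equiv f^{m^{i-1}}\bmod g\mr,\qquad\pol(f_i)\le E .$$
Each squaring lowers the precision by at most $E$. There are fewer than $r\beta\le rm$
squarings, so the $f_i$ are known to precision $\Pi+Erm$. At each place of $\mpp$ we
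therefore know the power series $\widehat f_i:=\tau^Ef_i$ and $\widehat h:=\tau^Eh$
modulo $\tau^{\Pi+Erm+1}$.

Write $\nu=\sum_i\nu_im^{i-1}$ with digits $0\le\nu_i<m$, and let
$|\nu|:=\sum_i\nu_i<rm$. Then $f^\nu\equiv\prod_if_i^{\nu_i}\bmod g\mr$. By
(\ref{eq:trace}),
$$\Tr_g(hf^\nu)=-\sum_{P\in\mpp}\Tr_{k_P/k}\Big(\big[\tau^{E(|\nu|+1)}\big]\
\widehat h\cdot\frac{\tau\,dg/d\tau}{g}\cdot\prod_{i=1}^r\widehat f_i^{\,\nu_i}\Big),$$
where the bracket extracts a coefficient of the expansion at $P$. The quotient is a
power series, and the index $E(|\nu|+1)\le Erm$ does not depend on $P$. For the places
of a fixed degree we may therefore add the power series before extracting the
coefficient and taking the trace. Lemma \ref{lem:ku}(ii) provides these sums for all
$\nu$ at once. This proves (i).

For (ii) write $\Phi=\sum_\nu\Phi_\nu T^\nu$ and put
$\eta:=\sum_\nu\Phi_\nu\prod_if_i^{\nu_i}$. At each place of $\mpp$ we have
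$$\tau^{Erm}\,\eta=\sum_\nu\Phi_\nu\,\tau^{E(rm-|\nu|)}\prod_{i=1}^r\widehat
f_i^{\,\nu_i}.$$
The right hand side is the value at $(\widehat f_1,\ldots,\widehat f_r)$ of a polynomial
over $k[\tau]$ which does not depend on the place. We compute these values modulo
$\tau^{\Pi+Erm}$ by Lemma \ref{lem:ku}(i).
\end{proof}

\section{The complexity of elimination.}\label{sec:elim}

\subsection{Square systems.}\label{sec:square}

Let $P$ be a place with $t(P)=0$ at which all $w_i$ are regular. Each $k$--embedding of
$k_P$ into $\ok$ sends $w(P)$ to a solution $\xi\in\ok^L$ of (\ref{eq:square}). We call
these solutions the {\em limit points} and denote their set by $Z_0$. For $\xi\in Z_0$
let $\mu_\xi$ be the sum of $\ord_Pt$ over all pairs of a place and an embedding which
give $\xi$. Then $\mu_\xi\ge1$ and $\sum_\xi\mu_\xi\le D<p$.

\begin{lemma}\label{lem:limit}
Every isolated solution $\xi$ of (\ref{eq:square}) belongs to $Z_0$.
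\end{lemma}

\begin{proof}
Consider an irreducible component through $(0,\xi)$ of the variety $H_1=\cdots=H_L=0$ in
$\A^1\times\A^L$. It has positive dimension. As $\xi$ is isolated, it is not contained in
$T=0$, and so it dominates $\A^1$. Since $\ma$ has finite dimension over $k(t)$, the
component is a curve whose function field is a factor of $\ma\otimes_k\ok$. A point of
its normalization above $(0,\xi)$ gives the required place and embedding.
\end{proof}

\begin{proposition}\label{prop:square}
A geometric resolution of $Z_0$ can be computed in time $\sT$. The error probability,
including the choice of the deformation, is $O(4^L)/p$.
\end{proposition}

\begin{proof}
Choose an affine form $u\in k[W]$ uniformly at random, and denote its class in $\ma$ also
by $u$. We require:
\begin{itemize}
\item[(U1)] $\ord_Pu=\min(0,\ord_Pw_1,\ldots,\ord_Pw_L)$ for all $P\in\mpp$ and for all
$P$ with $t(P)=0$;
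\item[(U2)] $u$ is injective on $Z_0$.
\end{itemize}
Condition (U1) fails at a given place with probability at most $1/p$, and at most $(L+2)D$
places are involved. Condition (U2) fails with probability at most $D^2/p$. Together with
Lemma \ref{lem:generic} this gives the stated error probability. Assume now that (U1) and
(U2) hold. In particular, $1/u$ and the $w_i/u$ are regular on $\mpp$ and at the places
above $t=0$.
\smallskip

{\em Step 1: the zeros of $u$.} Put $g:=t^{2L+1}u$. By Proposition \ref{prop:curve}(iv) we
have $g\in t\mr$. Its order is $-1$ on $\mpp_1$ and $-(2L+1)$ on $\mpp_\infty$. Hence $g$
is a modulus, and
$$\dim_k\mr/g\mr=(2L+1)D+\sum_S\deg\delta_S\le(3L+1)D<\min(m^r,p).$$
Put $E:=K+2L+1$. Proposition \ref{prop:arith}(i) with $f=t$ and $h=1$ gives the traces
$\Tr_g(t^\nu)$. From them we obtain the characteristic polynomial $\chi\in k[T]$ of $t$ on
$\mr/g\mr$. By the Cayley--Hamilton Theorem, $\chi(t)\in g\mr$. Let $\Phi$ be the
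polynomial obtained from $\chi$ by removing all factors $T$ and normalizing it such that
$\Phi(0)=1$.

We claim that $\Phi(t)/u$ and the $\Phi(t)w_i/u$ belong to $\mr$. At a place $P\notin\mpp$
with $t(P)\ne0$, the $w_i$ are regular and
$\ord_P\Phi(t)=\ord_P\chi(t)\ge\ord_Pg=\ord_Pu$. At a place with $t(P)=0$ the claim
follows from (U1).
\smallskip

{\em Step 2: functions vanishing on the escaping branches.} By Proposition
\ref{prop:arith}(ii) we compute an element $\eta=\Phi(t)+qg$ with $q\in\mr$ and
$\pol(\eta)\le E':=Erm$. We do so to precision $2E'rm$. With $w_0:=1$, define
$$\varphi_i:=\eta\,\frac{w_i}{u}=\Phi(t)\,\frac{w_i}{u}+t\,q\cdot t^{2L}w_i
\qquad(0\le i\le L).$$
The first expression shows that $\pol(\varphi_i)\le E'$, and it gives $\varphi_i$ to the
same precision as $\eta$. The second one shows that $\varphi_i\in\mr$ and that
$$\varphi_i(P)=(w_i/u)(P)\qquad\text{whenever }t(P)=0 .$$
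In particular, by (U1), $\varphi_0(P)=0$ at exactly those places above $t=0$ at which some
$w_i$ has a pole.
\smallskip

{\em Step 3: the parametrization.} We apply Proposition \ref{prop:arith}(i) with the
modulus $t$, the bound $E'$ and $f=\varphi_0$. It gives $\Tr_t(\varphi_0^\nu)$ and
$\Tr_t(\varphi_i\varphi_0^\nu)$ for $1\le i\le L$ and $1\le\nu\le2D$. Since $\nu\ge1$, only
the limit points contribute to the middle term of (\ref{eq:trace}). Therefore
\begin{align*}
\sum_{\nu\ge1}\Tr_t(\varphi_0^\nu)\,T^{\nu-1}
&=\sum_{\xi\in Z_0}\frac{\mu_\xi}{u(\xi)-T}=:\frac{R_0}{Q},\\
\sum_{\nu\ge1}\Tr_t(\varphi_i\varphi_0^\nu)\,T^{\nu-1}
&=\sum_{\xi\in Z_0}\frac{\xi_i}{u(\xi)}\cdot\frac{\mu_\xi}{u(\xi)-T}=:\frac{R_i}{Q},
\end{align*}
where $Q:=\prod_{\xi\in Z_0}(T-u(\xi))$. The values $u(\xi)$ are nonzero and distinct, and
no $\mu_\xi$ vanishes in $k$. Hence $R_0/Q$ is a reduced fraction with
$\deg R_0<\deg Q\le D$. We recover it from the first $2D$ terms by Pad\'e approximation, and
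then each $R_i$ by one multiplication. Comparing residues at $T=u(\xi)$ gives
$\xi_i=u(\xi)R_i(u(\xi))/R_0(u(\xi))$. Thus $u$, $Q$ and the polynomials
$v_i:=TR_i/R_0\bmod Q$ form a geometric resolution of $Z_0$.

All pole orders and precisions that occur are $m^{O(1)}$. The total time is therefore $\sT$.
\end{proof}

\subsection{Arbitrary systems over prime fields.}

We shall cut solution sets by random hyperplanes. The following estimate is standard, and
it holds over any algebraically closed field.

\begin{lemma}\label{lem:slice}
Let $V\subset\A^n$ be a nonempty variety of degree at most $D$. Let $\ell$ be an affine form
whose coefficients are chosen independently and uniformly from a finite set $\Omega$. With
probability at least $1-2D/\#\Omega$, the variety $V\cap\{\ell=0\}$ has dimension
$\dim V-1$.
\end{lemma}

\begin{proof}
Fix a point on each irreducible component. If $\ell$ vanishes at none of them, the dimension
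drops. If $\dim V\ge1$, fix a curve of degree at most $D$ in a component of maximal
dimension. If the linear part of $\ell$ vanishes at none of the at most $D$ points at
infinity of this curve, then the hyperplane meets the curve in $\A^n$. In this case the
dimension drops by only one. Each of these at most $2D$ conditions fails with probability at
most $1/\#\Omega$.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:fp}
There are a constant $c$ and a probabilistic algorithm with the following properties. Let
$p>c\,4^L$ be a prime, and let a system of nonscalar length $L$ and size $s$ in $n$ unknowns
over $\F_p$ be given. Let $V\subset\A^n(\overline{\F}_p)$ be its solution set. In time
$2^{L+O(\sqrt{L\log L})}s^{O(1)}$ the algorithm computes
\begin{itemize}
\item[(i)] a geometric resolution of a finite subset of $V$ which contains all isolated points
of $V$, with error probability at most $c\,4^L/p$;
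\item[(ii)] the dimension of $V$, with error probability at most $c\,(n+1)4^L/p$.
\end{itemize}
In particular, if $V$ is finite, the algorithm computes a geometric resolution of $V$.
\end{theorem}

\begin{proof}
(i) We solve the linear equations of (\ref{eq:system}). If they are inconsistent, we return
the empty set. Otherwise we identify their solution space with $\A^\nu$. Then $V\subset\A^\nu$
is defined by the $L$ polynomials $F_j:=a_jb_j-c_j$. If $\nu>L$, there are no isolated points
and we return the empty set.

Let $\nu\le L$. Choose a random $\nu\times L$ matrix $\Gamma$ over $k$, and put
$(g_1,\ldots,g_\nu)^{\top}:=\Gamma F$, where $F:=(F_1,\ldots,F_L)^{\top}$. The variety
$\{g_1=\cdots=g_i=0\}$ has at most $2^i$ irreducible components. On a component which is not
contained in $V$, the polynomial $g_{i+1}$ vanishes identically with probability at most $1/p$.
Hence, with probability $1-O(D)/p$, the matrix $\Gamma$ has rank $\nu$ and
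$V':=\{g_1=\cdots=g_\nu=0\}$ is the union of $V$ and a finite set. Then each isolated point of
$V$ is isolated in $V'$.

Let the columns of the $L\times(L-\nu)$ matrix $\Lambda$ form a basis of the kernel of $\Gamma$,
and let $Y$ be a column of $L-\nu$ new unknowns. The equations $F=\Lambda Y$ form a square
system (\ref{eq:square}), since $\Lambda Y$ can be added to the forms $c_j$. Its solution set
projects isomorphically onto $V'$, and $V$ corresponds to $Y=0$. We apply Proposition
\ref{prop:square} to this system. Then we replace $Q$ by its greatest common divisor with the
parametrizations of the unknowns $Y$, and we return to the original coordinates. By Lemma
\ref{lem:limit} the resulting subset of $V$ contains all isolated points.

(ii) For $0\le i\le n$ let $V_i$ be the intersection of $V$ with the first $i$ of $n$ random
hyperplanes. Each $V_i$ is defined by a system of nonscalar length $L$. By Lemma
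\ref{lem:slice}, with probability at least $1-2nD/p$ the following holds: $V_i$ is empty for
$i>\dim V$, and if $V\ne\emptyset$, then $V_{\dim V}$ is finite and nonempty. We apply (i) to all
$V_i$. The dimension of $V$ is the largest $i$ for which the result is nonempty, and it is $-1$
if there is no such $i$.
\end{proof}

For the zero--dimensional elimination problems which are studied in \cite{CGHMP03} we obtain the
following consequence. The circuit of the polynomial to be eliminated does not enter the exponent.

\begin{corollary}
In the situation of Theorem \ref{thm:fp} suppose that $V$ is finite. Let
$F\in\F_p[X_1,\ldots,X_n]$ be given by a division--free circuit of size $s'$. Then all
coefficients of the elimination polynomial $\prod_{\xi\in V}(Y-F(\xi))$ can be computed in time
$2^{L+o(L)}(ss')^{O(1)}$, with error probability at most $c\,4^L/p$.
\end{corollary}

\begin{proof}
Evaluate the circuit at $(v_1,\ldots,v_n)$ in $k[T]/(Q)$, obtaining an element $f$. The
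elimination polynomial is the characteristic polynomial of $f$, and it is determined by the traces
of $f,f^2,\ldots,f^D$. The trace form is read off from the expansion of $Q'/Q$. By the power
projection algorithm of \cite[Section 7]{KU11}, the values of a linear form of $k[T]/(Q)$ on these
powers can be computed in time $D^{1+o(1)}(\log p)^{O(1)}$.
\end{proof}

\subsection{Systems over the integers.}

\begin{theorem}\label{thm:z}
There is a probabilistic algorithm with error probability at most $1/3$ which, for any system of
nonscalar length $L$ and size $s$ over $\Z$, computes the dimension of its complex solution set
$V$, and the cardinality of $V$ if $V$ is finite. Its running time is
$2^{L+O(\sqrt{L\log L})}s^{O(1)}$. In particular, Hilbert's Nullstellensatz can be decided within
this time.
\end{theorem}

\begin{proof}
Choose $n$ affine forms with random coefficients in $\{1,\ldots,20nD\}$, and define
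$V_0,\ldots,V_n\subset\A^n(\C)$ as in the preceding proof. With probability at least $9/10$, the
$V_i$ with $i\ge\dim V$ are finite, those with $i>\dim V$ are empty, and $V_{\dim V}$ is nonempty
if $V$ is. We have $n,L\le s$, and the coefficients of the equations have $O(s)$ bits. By Lemma
\ref{lem:doss} there are only $2^{O(s)}$ primes modulo which one of these finite sets changes its
cardinality.

Choose a random prime $p$ with $Cs$ bits, for a sufficiently large constant $C$. With probability
at least $9/10$ it is none of these primes. Apply Theorem \ref{thm:fp}(i) to the reductions modulo
$p$ of all $n+1$ systems. The total error probability of these calls is at most $1/10$. For
$i\ge\dim V$ the degree of the polynomial $Q$ returned is $\#V_i$. Hence $\dim V$ is the largest
$i$ for which this degree is positive, or $-1$ if there is none. If $V$ is finite, the degree
obtained for $i=0$ is $\#V$.
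\end{proof}

\section{The optimality of the B\'ezout bound.}\label{sec:lower}

The usual translation of a Boolean formula into polynomial equations spends at least one
multiplication on each clause. It yields a lower bound $2^{\gamma L}$ only for some small constant
$\gamma$. In order to reach the exponent one, we have to check all clauses at a cost which is
negligible compared with the number of variables.

\subsection{Packing clauses into products.}

\begin{proposition}\label{prop:pack}
Fix integers $d\ge2$ and $\kappa,C,a\ge1$, and let $b:=\lfloor a\log d\rfloor$. From a
$\kappa$--CNF formula in $n$ variables with at most $Cn$ clauses one can construct in polynomial
time $N+1$ equations over $\Z$, of degree at most $d$ in
$$N=\frac ab\,n+O(\sqrt n\log n)$$
unknowns, which have a complex solution if and only if the formula is satisfiable. For $d=2$ and
$a=1$ they form a system of nonscalar length at most $N$.
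\end{proposition}

\begin{proof}
Divide the Boolean variables into groups of $b$. Encode each group by $a$ unknowns with values in
$\{0,\ldots,d-1\}$, using a fixed surjection $\{0,\ldots,d-1\}^a\to\{0,1\}^b$. This gives unknowns
$X_1,\ldots,X_{n'}$ with $n':=a\lceil n/b\rceil$.

A clause depends on at most $\lambda:=\kappa a$ of them. Hence the formula is satisfied exactly when
none of at most $d^\lambda Cn$ {\em forbidden patterns} occurs. Here a pattern is a conjunction of
$\lambda$ conditions of the form $X_i=c$, with repetitions allowed. Apart from trivial cases we may
repeat patterns until their number is a square $\mu^2$ with $\mu=O(\sqrt n)$. We arrange them in a
$\mu\times\mu$ array. Let $\chi_{i,j,l}$ be the univariate polynomial over $\Q$, of degree at most
$d-1$, which on $\{0,\ldots,d-1\}$ is the indicator function of the $l$--th condition of the pattern
in row $i$ and column $j$.

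Let $q_1,\ldots,q_\mu$ be the first $\mu$ primes larger than $\mu$, and let $M:=q_1\cdots q_\mu$.
Then $\log M=O(\sqrt n\log n)$. Choose integers $0\le e_j<M$ with $e_j\equiv1\bmod q_j$ and
$e_j\equiv0\bmod q_{j'}$ for $j'\ne j$. Put
$$F_{i,l}:=\sum_{j=1}^\mu e_j\,\chi_{i,j,l},\qquad
\Sigma:=\sum_{i=1}^\mu\prod_{l=1}^\lambda F_{i,l}.$$
For $x\in\{0,\ldots,d-1\}^{n'}$ the value $\Sigma(x)$ is an integer between $0$ and
$\mu(\mu M)^\lambda$, and
$$\Sigma(x)\equiv\sum_{i=1}^\mu\prod_{l=1}^\lambda\chi_{i,j,l}(x)\pmod{q_j}.$$
The right hand side is the number of patterns of column $j$ which occur in $x$. It lies between $0$
and $\mu<q_j$. Therefore $x$ encodes a satisfying assignment if and only if $M$ divides $\Sigma(x)$.

Let $\iota$ be the least integer with $2^\iota>\mu(\mu M)^\lambda$, so that $\iota=O(\sqrt n\log n)$.
Consider the following equations in the unknowns $X_i$, $Z_i$ and $Y_{i,l}$:
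\begin{align*}
X_i(X_i-1)\cdots(X_i-d+1)&=0&&(1\le i\le n'),\\
Z_i(Z_i-1)&=0&&(1\le i\le\iota),\\
Y_{i,1}=F_{i,1},\qquad Y_{i,l}&=Y_{i,l-1}\,F_{i,l}&&(1\le i\le\mu,\ 2\le l\le\lambda),\\
\sum_{i=1}^\mu Y_{i,\lambda}&=M\sum_{i=1}^\iota2^{i-1}Z_i .
\end{align*}
There are $N:=n'+\iota+\mu\lambda$ unknowns and $N+1$ equations of degree at most $d$. They have a
complex solution if and only if $M$ divides $\Sigma(x)$ for some $x\in\{0,\ldots,d-1\}^{n'}$. It
remains to clear denominators. For $d=2$ the $F_{i,l}$ are affine forms over $\Z$, and each of the
first $N$ equations contains at most one multiplication.
\end{proof}

The first $N$ equations define a reduced zero--dimensional variety, and the last equation is linear.
Thus the hard instances ask only whether one elimination polynomial vanishes at the origin.

\subsection{The lower bound.}

\begin{theorem}\label{thm:lower}
Assume the Strong Exponential Time Hypothesis, and let $0<\varepsilon<1$. Then no bounded--error
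algorithm decides the existence of a complex solution
\begin{itemize}
\item[(i)] for systems of nonscalar length $L$ and size $s$ over $\Z$, in time
$2^{(1-\varepsilon)L}s^{O(1)}$;
\item[(ii)] for $N+1$ equations over $\Z$ in $N$ unknowns, of a fixed degree at most $d$ with
$d\ge2$ and of total bit length $s$, in time $d^{(1-\varepsilon)N}s^{O(1)}$.
\end{itemize}
\end{theorem}

\begin{proof}
Suppose that such an algorithm exists. In case (i) take $d=2$ and $a=1$. In case (ii) take $a$ so
large that $(1-\varepsilon)\,a\log d/b\le1-\varepsilon/2$, where $b=\lfloor a\log d\rfloor$. Let
$\kappa$ be arbitrary and let a $\kappa$--CNF formula in $n$ variables be given. We apply the
Sparsification Lemma with $\eta=\varepsilon/4$, and then Proposition \ref{prop:pack} to each of the
resulting formulas. Each system is decided in time $2^{(1-\varepsilon/2)n+o(n)}$. After $O(n)$
repetitions of each call, all answers are simultaneously correct with probability at least $2/3$. The
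total time is $2^{(1-\varepsilon/4)n+o(n)}$ for every $\kappa$, contrary to the hypothesis.
\end{proof}

Theorems \ref{thm:z} and \ref{thm:lower} may be summarized as follows.

\begin{corollary}
Let $\gamma^*$ be the infimum of the real numbers $\gamma$ such that Hilbert's Nullstellensatz for
systems of nonscalar length $L$ and size $s$ over $\Z$ can be decided with bounded error in time
$2^{\gamma L}s^{O(1)}$. Then $\gamma^*\le1$, and under the Strong Exponential Time Hypothesis
$\gamma^*=1$.
\end{corollary}

\section{Conclusions.}

The results of \cite{CGHMP03} suggested that the exponential cost of elimination cannot be removed by
a better data structure. Theorem \ref{thm:lower} confirms this, under a hypothesis about Boolean
formulas, for algorithms with arbitrary data structures and arbitrary branchings, and it identifies
the B\'ezout number as the exact obstacle. On the other hand, the square of the B\'ezout number is no
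obstacle. It reflects the practice of writing down a deformation curve in full, and it disappears when
only short expansions at the poles are stored. Multiplicities and components at infinity do not change
the exponent.

Three questions remain open here. First, the algorithm needs a large characteristic, because it
recovers polynomials and multiplicities from traces. This causes no loss over $\C$, but it excludes
fields of small characteristic. Secondly, $N$ general quadrics in $N$ unknowns require a nonscalar
length of order $N^2$, so that Theorem \ref{thm:fp} does not solve them in time $2^{N+o(N)}$. Thirdly,
the geometric degree of a particular system may be much smaller than $2^L$, and we do not obtain a
running time almost linear in that degree. In the last two cases the poles of the natural deformation
curves carry no evident grid structure, and a substitute for Lemma \ref{lem:approx} would be needed.

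\appendix
\section{Appendix.}

\subsection{Proof of Lemma \ref{lem:ku}.}

We follow the method of \cite{KU11}. In both tasks each output is a sum of at most $m^r$ products of
at most $rm$ input entries.

Write $\F_{p^j}$ as a quotient of $\F_p[\Theta]$, and lift the entries to polynomials of
$\Z[\Theta,\tau]$ with coefficients in $\{0,\ldots,p-1\}$ and degrees less than $j$ and $\Pi$. It
suffices to perform the task over $\Z[\Theta,\tau]$ and to reduce the results. These have degrees less
than $rmj$ and $rm\Pi$, and nonnegative coefficients bounded by $m^r(pj\Pi)^{rm}$. By substituting
suitable powers of two for $\Theta$ and $\tau$ we arrive at the same task over $\Z$. Its inputs and
outputs are nonnegative integers with at most $\lambda$ bits, where
$\lambda=(m\,\Pi\log p)^{O(1)}$ and $\lambda\ge m$.

The outputs are determined by their residues modulo the primes $\ell\le c_1\lambda$, for an absolute
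constant $c_1$. For each such $\ell$ we reduce the inputs modulo $\ell$ and lift them to
$\{0,\ldots,\ell-1\}$. The new outputs are bounded by $m^r\ell^{rm}$. They are therefore determined by
their residues modulo the primes $\ell'\le\lambda':=c_2\,rm\log\lambda$, for an absolute constant
$c_2\ge1$.

Modulo $\ell'$ we perform task (i) by evaluating $h$ at all points of $\F_{\ell'}^r$, one variable at a
time, and looking up the required values. For task (ii) we first add up the weights of the points with
the same residue. Then we apply the matrix $(x^\nu)_{0\le\nu<m,\ x\in\F_{\ell'}}$ along each of the $r$
coordinates of this table. In both cases the time is $(\lambda')^r\lambda^{O(1)}$.

There are $\lambda^{O(1)}$ pairs $(\ell,\ell')$, and all reductions and Chinese remainder computations
take time $m^r\lambda^{O(1)}$. Since $(\log_e\lambda)^r\le r!\,\lambda$, the total time is
$m^r\,r^{O(r)}\lambda^{O(1)}=\sT\,\Pi^{O(1)}$. \qed

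{\footnotesize
\begin{thebibliography}{GHMMP98}

\bibitem[AGS26]{AGS26} R. Andrews, A. Garg, \'E. Schost. Hilbert's Nullstellensatz is in the counting
hierarchy. arXiv:2602.17904, 2026.

\bibitem[Bar86]{Bar86} P. Barrett. Implementing the Rivest Shamir and Adleman public key encryption
algorithm on a standard digital signal processor. {\em CRYPTO '86}, 311--323.

\bibitem[BBL+24]{BBL24} A. Bariant, A. Boeuf, A. Lemoine, I. Manterola Ayala, M. {\O}ygarden,
L. Perrin, H. Raddum. The algebraic FreeLunch: efficient Gr\"obner basis attacks against
arithmetization-oriented primitives. {\em CRYPTO 2024}, LNCS 14923, 139--173.

\bibitem[BFSS06]{BFSS06} A. Bostan, P. Flajolet, B. Salvy, \'E. Schost. Fast computation of special
resultants. {\em J. Symbolic Comput.} 41:1--29, 2006.

\bibitem[BSS03]{BSS03} A. Bostan, B. Salvy, \'E. Schost. Fast algorithms for zero-dimensional polynomial
systems using duality. {\em Appl. Algebra Engrg. Comm. Comput.} 14:239--272, 2003.

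\bibitem[Can90]{Can90} J. Canny. Generalised characteristic polynomials. {\em J. Symbolic Comput.}
9:241--250, 1990.

\bibitem[CGHMP03]{CGHMP03} D. Castro, M. Giusti, J. Heintz, G. Matera, L.M. Pardo. The hardness of
polynomial equation solving. {\em Found. Comput. Math.} 3:347--420, 2003.

\bibitem[Che20]{Che20} L. Chen. On the hardness of approximate and exact (bichromatic) maximum inner
product. {\em Theory of Computing} 16, Article 4, 2020.

\bibitem[DOSS19]{DOSS19} C. D'Andrea, A. Ostafe, I.E. Shparlinski, M. Sombra. Reductions modulo primes of
systems of polynomial equations and algebraic dynamical systems. {\em Trans. Amer. Math. Soc.}
371:1169--1198, 2019. arXiv:1505.05814.

\bibitem[GG13]{GG13} J. von zur Gathen, J. Gerhard. {\em Modern Computer Algebra}, 3rd edition. Cambridge
University Press, 2013.

\bibitem[GHMMP98]{GHMMP98} M. Giusti, J. Heintz, J.E. Morais, J. Morgenstern, L.M. Pardo. Straight-line
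programs in geometric elimination theory. {\em J. Pure Appl. Algebra} 124:101--146, 1998.

\bibitem[GLS01]{GLS01} M. Giusti, G. Lecerf, B. Salvy. A Gr\"obner free alternative for polynomial system
solving. {\em J. Complexity} 17:154--211, 2001.

\bibitem[Hei83]{Hei83} J. Heintz. Definability and fast quantifier elimination in algebraically closed
fields. {\em Theoret. Comput. Sci.} 24:239--277, 1983.

\bibitem[HKPSW00]{HKPSW00} J. Heintz, T. Krick, S. Puddu, J. Sabia, A. Waissbein. Deformation techniques
for efficient polynomial equation solving. {\em J. Complexity} 16:70--109, 2000.

\bibitem[HL21a]{HL21a} J. van der Hoeven, G. Lecerf. On the complexity exponent of polynomial system
solving. {\em Found. Comput. Math.} 21:1--57, 2021.

\bibitem[HL21b]{HL21b} J. van der Hoeven, G. Lecerf. Fast computation of generic bivariate resultants.
{\em J. Complexity} 62:101499, 2021.

\bibitem[IP01]{IP01} R. Impagliazzo, R. Paturi. On the complexity of $k$-SAT. {\em J. Comput. System Sci.}
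62:367--375, 2001.

\bibitem[IPZ01]{IPZ01} R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential
complexity? {\em J. Comput. System Sci.} 63:512--530, 2001.

\bibitem[KM07]{KM07} K. Khuri-Makdisi. Asymptotically fast group operations on Jacobians of general curves.
{\em Math. Comp.} 76:2213--2239, 2007.

\bibitem[Koi96]{Koi96} P. Koiran. Hilbert's Nullstellensatz is in the polynomial hierarchy.
{\em J. Complexity} 12:273--286, 1996.

\bibitem[KU11]{KU11} K.S. Kedlaya, C. Umans. Fast polynomial factorization and modular composition.
{\em SIAM J. Comput.} 40:1767--1802, 2011.

\bibitem[Lec03]{Lec03} G. Lecerf. Computing the equidimensional decomposition of an algebraic closed set by
means of lifting fibers. {\em J. Complexity} 19:564--596, 2003.

\bibitem[MS87]{MS87} A. Morgan, A. Sommese. A homotopy for solving general polynomial systems that respects
$m$-homogeneous structures. {\em Appl. Math. Comput.} 24:101--113, 1987.

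\bibitem[Rou99]{Rou99} F. Rouillier. Solving zero-dimensional systems through the rational univariate
representation. {\em Appl. Algebra Engrg. Comm. Comput.} 9:433--461, 1999.

\bibitem[Sho94]{Sho94} V. Shoup. Fast construction of irreducible polynomials over finite fields.
{\em J. Symbolic Comput.} 17:371--391, 1994.

\bibitem[SS18]{SS18} M. Safey El Din, \'E. Schost. Bit complexity for multi-homogeneous polynomial system
solving: application to polynomial minimization. {\em J. Symbolic Comput.} 87:176--206, 2018.

\bibitem[Sti09]{Sti09} H. Stichtenoth. {\em Algebraic Function Fields and Codes}, 2nd edition. Springer,
2009.

\bibitem[Vil23]{Vil23} G. Villard. Elimination ideal and bivariate resultant over finite fields.
{\em Proceedings of ISSAC 2023}.

\end{thebibliography}
}

\end{document}
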